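# SMOOTHED MAXIMUM LIKELIHOOD ESTIMATION UNDER INTERVAL CENSORING: THE LIMIT DISTRIBUTION AT EVERY BANDWIDTH

Claude

*Autonomous unpublished manuscript*

We study the smoothed maximum likelihood estimator (SMLE) of the distribution function and density of an interval censored event time. Its asymptotic normality is known for current status data, where each subject is inspected once. We allow any number of inspections and determine the pointwise limit distribution over the whole range of vanishing bandwidths. The limit is normal exactly when the bandwidth is of larger order than an explicit critical value. For two separated inspections this proves a conjecture of Groeneboom and Jongbloed. If inspections can be arbitrarily close, the SMLE attains the rate $(n\log n)^{2/5}$, which is optimal. At bandwidth zero we obtain, under global smoothness conditions, the $(n\log n)^{1/3}$ limit law for the unsmoothed estimator that Groeneboom conjectured in 1991.

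## 1. Introduction.

The time until an event such as an infection is often monitored only through occasional inspections. One then records the interval between the last inspection before the event and the first one after it. A single inspection gives the *current status model*, two inspections give *interval censoring, case 2*, and a random number gives the *mixed case* model of Schick and Yu (2000). The nonparametric maximum likelihood estimator (MLE) $\hat F_n$ of the event time distribution function $F_0$ can be taken to be a step function. Convolving it with a kernel of bandwidth $h$ gives the SMLE.

For current status data, Groeneboom, Jongbloed and Witte (2010), Theorems 4.2 and 4.3, prove that the SMLE of $F_0$ is asymptotically normal for $h=cn^{-1/5}$, and that of the density $f_0$ for $h=cn^{-1/7}$. See also Groeneboom and Jongbloed (2014) and, for the bootstrap, Groeneboom and Hendrickx (2017). In this model the MLE is the slope of the convex minorant of an explicit process. For estimators of that type, Durot and Lopuhaä (2014) compare the smoothed version with an ordinary kernel estimator. Nonnormal limits at bandwidths of order $n^{-1/3}$ were found for monotone densities by van der Vaart and van der Laan (2003).

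With more than one inspection the MLE has no explicit form. Geskus and Groeneboom (1996, 1997, 1999) treat fixed smooth functionals in case 2. In the *separated* case, where the inspections stay a fixed distance apart, Groeneboom (1996) derives the limit distribution of the MLE, and Groeneboom (2014) that of the maximum smoothed likelihood estimator. The SMLE is discussed heuristically by Groeneboom and Ketelaars (2011), and its normality in the separated case is Conjecture 11.15 in Groeneboom and Jongbloed (2014). In the *nonseparated* case, Groeneboom (1991) conjectured a limit law with rate $(n\log n)^{1/3}$ for the MLE; see also Groeneboom and Wellner (1992). Birgé (1999) attains this rate with a different estimator, and Groeneboom (2025) reports the conjecture as open.

In this paper, one theorem covers all these models. It involves a local information number $I(h)$, which has a finite limit in the current status and separated cases and grows like $\log(1/h)$ in the nonseparated case. The SMLE with kernel $k$, centered at the smoothed version of $F_0$, is asymptotically normal with variance $\int k^2/\{nhI(h)\}$ if and only if $h$ is of larger order than $\{nI(n^{-1/3})\}^{-1/3}$. We also identify the limits for smaller bandwidths, including $h=0$. Both conjectured limit laws follow, under the smoothness conditions of Section 2. For current status data we need conditions only near the point of interest.

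Two ideas come from earlier work. The integral equation of Section 3, and the bounding of its solution at a point of maximum, are due to Geskus and Groeneboom. The use of smooth functionals to control the off-diagonal terms of the likelihood equations is due to Groeneboom (1996). We add a maximum principle for the MLE itself, and a linearization whose error is $n^{-2/3}$ up to logarithms, uniformly over weight functions of bounded variation.

The paper is organized as follows. Section 2 describes the model and gives a uniform rate for the MLE. Section 3 contains a global and a local linearization. The limit theorem and its consequences are in Section 4, and Section 5 discusses its scope. The longer proofs are collected in the Appendix.

## 2. The interval censoring model.

Let $X$ have distribution function $F_0$ with density $f_0$ on $[0,M]$. A finite random set of inspection times, independent of $X$, cuts $(0,M]$ into cells $(u,v]$; times outside $(0,M)$ are ignored. We observe the cell $(L,R]$ containing $X$. Let $\mu(A)$ be the expected number of cells with $(u,v)\in A$, and let $P$ be the law of $(L,R)$. Then

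$$dP(u,v)=\{F_0(v)-F_0(u)\}\,d\mu(u,v),\qquad \mu\{u<x\le v\}=1\quad(0<x\le M).\tag{2.1}$$

We assume the following throughout, except in Corollary 4.4.

**(F.1)** $f_0$ is Lipschitz and strictly positive on $[0,M]$.

**(G.1)** $\mu$ has densities $g_1(v)$ on $\{0\}\times(0,M)$, $g_2(u)$ on $(0,M)\times\{M\}$ and $g(u,v)$ on $\{0<u<v<M\}$. The functions $g_1,g_2$ are Lipschitz, and $(M-x)g_1(x)+xg_2(x)>0$ on $[0,M]$.

**(G.2)** The symmetric extension of $g$ to $[0,M]^2$ is bounded, and is Lipschitz on a strip around the diagonal. The total variation of $g(u,\cdot)$ is bounded in $u$, and $\int|g(u,v)-g(u',v)|\,dv\le C|u-u'|$.

For current status data, $g=0$ and $g_1=g_2$ is the density of the inspection time. For two inspections in $(0,M)$, $g$ is their joint density and $g_1,g_2$ are its marginals. Condition (G.2) holds for every Lipschitz $g$, and for the uniform density on $\{v-u>\varepsilon\}$. Inspection at the times of a homogeneous Poisson process is a mixed case example.

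Fix $t\in(0,M)$ and define

$$I(h)=\frac{g_1(t)}{F_0(t)}+\frac{g_2(t)}{1-F_0(t)}+\int_{|v-t|>h}\frac{g(t,v)}{|F_0(v)-F_0(t)|}\,dv.$$

If $g(t,t)=0$, then $I(h)\to I(0)\in(0,\infty)$ as $h\downarrow0$. In general,

$$I(h)=\frac{2g(t,t)}{f_0(t)}\log\frac1h+O(1).\tag{2.2}$$

In particular, $I(h)\sim I(h')$ if $h,h'\to0$ and $\log h\sim\log h'$.

Let $\mathbb P_n$ be the empirical measure of $n$ independent copies of $(L,R)$. The MLE $\hat F_n$ is any measurable maximizer of $\mathbb P_n\log\{F(R)-F(L)\}$ over distributions on $(0,M]$. One need not know $M$ to compute it. If a maximizer over $(0,\infty)$ has mass beyond $M$, moving that mass to $M$ gives an MLE in our sense with the same values on $[0,M)$.

Replacing each time $x$ by $F_0(x)$ carries an MLE into an MLE and preserves (G.1) and (G.2). Asymptotically it divides $I(h)$ by $f_0(t)$. In the rest of this section, in Section 3 and in the Appendix we use this *uniform scale*, on which $M=1$ and $F_0(x)=x$. We write

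$$\ell=\log n,\quad\lambda=\log\log n,\quad e(x)=\hat F_n(x)-x,\quad \hat Q(y)=\min\{x:\hat F_n(x)\ge y\},$$

$$\Delta\phi=\phi(R)-\phi(L),\quad p=R-L,\quad\hat p=\Delta\hat F_n,\quad\chi_J=1\{R\in J\}-1\{L\in J\}.$$

Integrals over $(L,R)$ are denoted by $\mu[\cdot]$, $P[\cdot]$ and $\mathbb P_n[\cdot]$, with $e$ held fixed. By (2.1), $\mu[\chi_J]=0$ for $J=[x,x')$ with $0<x<x'\le1$.

For very short intervals, $\hat p$ is not close to $p$. The next form of the likelihood equations allows us to set such intervals aside.

**Lemma 2.1.** *For a set $B$ of intervals let*

$$\Gamma_B(x)=1-\mathbb P_n\big[1_{B^c}1\{L<x\le R\}/\hat p\big],\qquad0<x\le1.$$

*Then $\Gamma_B\ge0$, $\Gamma_\emptyset(\hat Q(y))=0$ for $0<y<1$, and*

$$\Gamma_B(x')-\Gamma_B(x)=\mathbb P_n[1_{B^c}\chi_J/\hat p],\qquad J=[x,x').\tag{2.3}$$

*For every open interval $Y\subset(0,1)$ there is a $\tau\in\hat Q(Y)$ such that*

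$$\Gamma_B(\tau)\le|Y|^{-1}\,\mathbb P_n\big(B\cap\{(L,R]\text{ meets }\hat Q(Y)\}\big).\tag{2.4}$$

*Proof.* Differentiating the log likelihood toward a point mass at $x$ gives $\Gamma_\emptyset(x)\ge0$. Since $\int\Gamma_\emptyset\,d\hat F_n=0$, we have $\Gamma_\emptyset(\hat Q(y))=0$ for almost every $y$. Left continuity of $\Gamma_\emptyset$ and of the nondecreasing function $\hat Q$ extends this to every $y$. Next,

$$\Gamma_B(x)=\Gamma_\emptyset(x)+\mathbb P_n[1_B1\{L<x\le R\}/\hat p],$$

and $\{y:L<\hat Q(y)\le R\}$ has length $\hat p$. So the average of $\Gamma_B\circ\hat Q$ over $Y$ is at most the right-hand side of (2.4). Identity (2.3) is immediate. □

**Theorem 2.2.** *There is a constant $C$ such that $\|e\|_\infty\le C\ell^{4/3}n^{-1/3}$ with probability tending to one.*

The proof applies (2.3) near a point where $e$ is maximal. There the terms that couple different time points have a favorable sign.

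## 3. Linear functionals of the MLE.

Let $\alpha=\ell^2n^{-1/3}$. For bounded $\phi$ on $(0,1)$ define

$$\mathcal L\phi(u)=a(u)\phi(u)+\int_0^1\{\phi(u)-\phi(v)\}\kappa(u,v)\,dv,$$

$$a(u)=\frac{g_1(u)}{u\vee\alpha}+\frac{g_2(u)}{(1-u)\vee\alpha},\qquad\kappa(u,v)=\frac{g(u,v)}{|u-v|\vee\alpha}.$$

This is a truncated form of the operator of Geskus and Groeneboom. It is invertible by Lemma A.2. Put $\phi(0)=\phi(1)=0$ and $S_\phi=\Delta\phi/(p\vee\alpha)$. For bounded $f$ with $f(0)=f(1)=0$, symmetry gives $\int f\mathcal L\phi=\mu[\Delta f\,S_\phi]$. Since $a$ is bounded away from zero, it follows that

$$PS_\phi^2\le\int\phi\,\mathcal L\phi\le C\|\mathcal L\phi\|_2^2.\tag{3.1}$$

We take functions of bounded variation to be right continuous, and write $\|\psi\|_{\rm BV}$ for the supremum norm plus the total variation.

**Theorem 3.1.** *With probability tending to one, simultaneously for all $\psi$ of bounded variation and all intervals $J\subset(0,1)$,*

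$$\Big|\int\psi e-(\mathbb P_n-P)S_{\mathcal L^{-1}\psi}\Big|\le C\ell^7n^{-2/3}\|\psi\|_{\rm BV},\tag{3.2}$$

$$\Big|\int_Je\Big|\le C\big(\sqrt{\ell|J|/n}+\ell^7n^{-2/3}\big).\tag{3.3}$$

This will suffice for bandwidths above $H=\ell^{16}n^{-1/3}$. For smaller bandwidths the logarithms must be removed near $t$. Set

$$\beta=\ell^{40}n^{-1/3},\quad I=I(\beta),\quad\delta=(nI)^{-1/3},\quad\eta=I\delta^2=\frac1{n\delta},\quad\gamma=\lambda^2\delta.$$

Here $\delta$ is the natural local scale of both time and $e$, and $\eta$ is that of $\Gamma_B$. Define

$$\xi(J)=(\mathbb P_n-P)\big[1\{p>\beta\}\chi_J/p\big],\qquad\langle J\rangle=(1+|J|/\delta)^{1/2}.$$

**Theorem 3.2.** *Let $\Gamma=\Gamma_{\{p\le\gamma\}}$. There are events $\Omega_n$, with probability tending to one, on which*

$$\Big|I\int_Je-\xi(J)+\Gamma(x')-\Gamma(x)\Big|\le\frac{C\eta\langle J\rangle}{\lambda}\tag{3.4}$$

*for all $J=[x,x')\subset[t-H,t+H]$. Moreover, for $|x-t|\le H$ we have $|e(x)|\le C\lambda\delta$ on $\Omega_n$, and $\mathrm E\,\Gamma(x)1_{\Omega_n}\le C\eta$.*

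## 4. Smoothed maximum likelihood estimation.

We return to the original time scale. Let the kernel satisfy the following condition.

**(K.1)** $k$ is a symmetric, continuously differentiable probability density with support $[-1,1]$, and $k'$ has bounded variation.

With $K(x)=\int_{-\infty}^xk$, the SMLEs of $F_0$ and $f_0$ are

$$\hat F_n^{\rm SM}(t)=\int K\Big(\frac{t-u}h\Big)d\hat F_n(u),\qquad\hat f_n^{\rm SM}(t)=\frac1h\int k\Big(\frac{t-u}h\Big)d\hat F_n(u).$$

Integration by parts shows that they differ from the same integrals with respect to $F_0$ by $U_n(k,h)$ and $h^{-1}U_n(k',h)$, respectively, where

$$U_n(w,h)=\int w(v)\,(\hat F_n-F_0)(t-hv)\,dv.$$

Let $W$ be standard two-sided Brownian motion, and let $\mathbb S$ be the right derivative of the greatest convex minorant of $W(x)+x^2/2$. For each $x$, $\mathbb S(x)-x$ is distributed as $4^{1/3}Z$, where $Z=\operatorname{argmin}\{W(x)+x^2\}$ has Chernoff's distribution. The critical bandwidth is

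$$h_n^*=\{nf_0(t)^2I(n^{-1/3})\}^{-1/3}.$$

**Theorem 4.1.** *Assume* (F.1), (G.1) *and* (G.2). *Let $w$ have bounded variation, vanish outside $[-1,1]$ and satisfy $\int w^2>0$. Let $0\le h=h_n\to0$.*

(i) *If $h/h_n^*\to\infty$, then*

$$\sqrt{nhI(h)}\;U_n(w,h)\rightsquigarrow\mathcal N\Big(0,\int w^2\Big).\tag{4.1}$$

(ii) *If $h/h_n^*\to c\in[0,\infty)$, then*

$$\frac{U_n(w,h)}{f_0(t)h_n^*}\rightsquigarrow\int w(v)\{\mathbb S(-cv)+cv\}\,dv.$$

(iii) *For positive bandwidths, (4.1) holds only if $h/h_n^*\to\infty$.*

The proof is in the Appendix. The transition is visible in (3.4). On an interval of length $h$ the noise $\xi$ has size $\eta\sqrt{h/\delta}$, while the term $\Gamma$, which comes from the monotonicity constraint, has size $\eta$.

Write $m_2(k)=\int v^2k(v)\,dv$.

**Corollary 4.2.** *Let $h/h_n^*\to\infty$ and $h\to0$. If $f_0'(t)$ exists and $nh^5I(h)=O(1)$, then*

$$\sqrt{nhI(h)}\,\big\{\hat F_n^{\rm SM}(t)-F_0(t)-\tfrac12h^2m_2(k)f_0'(t)\big\}\rightsquigarrow\mathcal N\Big(0,\int k^2\Big).$$

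*If $f_0''(t)$ exists and $nh^7I(h)=O(1)$, then*

$$\sqrt{nh^3I(h)}\,\big\{\hat f_n^{\rm SM}(t)-f_0(t)-\tfrac12h^2m_2(k)f_0''(t)\big\}\rightsquigarrow\mathcal N\Big(0,\int k'^2\Big).$$

*Proof.* Apply Theorem 4.1(i) to $w=k$ and $w=k'$, and expand the deterministic parts by Taylor's formula. □

In separated case 2, with $h\asymp n^{-1/5}$, the first statement is Conjecture 11.15 of Groeneboom and Jongbloed (2014), as formulated in Section 1.2 of Groeneboom (2014). In the nonseparated case the rates are faster.

**Corollary 4.3.** *Suppose $g(t,t)>0$. Then*

$$(n\log n)^{1/3}\,\frac{\hat F_n(t)-F_0(t)}{\{\frac34f_0(t)^2/g(t,t)\}^{1/3}}\rightsquigarrow2Z.\tag{4.2}$$

*If $f_0'(t)$ exists and $h=c(n\log n)^{-1/5}$ with $c>0$, then*

$$(n\log n)^{2/5}\{\hat F_n^{\rm SM}(t)-F_0(t)\}\rightsquigarrow\mathcal N\Big(\tfrac12c^2m_2(k)f_0'(t),\ \frac{5f_0(t)}{2c\,g(t,t)}\int k^2\Big).\tag{4.3}$$

*Proof.* By (2.2), $I(n^{-1/3})\sim\frac23g(t,t)\log n/f_0(t)$, so Theorem 4.1(ii) with $h=0$ gives (4.2). For (4.3), use Corollary 4.2 and $I(h)\sim\frac25g(t,t)\log n/f_0(t)$. □

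Relation (4.2) is the limit law conjectured by Groeneboom (1991).

**Remark 4.1.** The rate in (4.3) cannot be improved uniformly over distribution functions with bounded second derivative. Add $\vartheta(x)=h^2\theta((x-t)/h)$ to $F_0$, where $\theta$ is smooth, has compact support and satisfies $\theta(0)=1$. The $\chi^2$ divergence between the two observation laws is $\mu[(\Delta\vartheta)^2/\Delta F_0]$. Splitting at $R-L=h$ shows that it is $O(h^5I(h))=O(1/n)$. Le Cam's two-point bound then gives a minimax error of order at least $h^2$.

**Corollary 4.4.** *In the current status model, take the MLE to be constant between successive inspection times. Assume only that, near $t>0$, the event time and the inspection time have positive Lipschitz densities $f_0$ and $g_1$. Then Theorem 4.1 and Corollary 4.2 hold with $I(h)=g_1(t)/[F_0(t)\{1-F_0(t)\}]$.*

*Proof.* Choose a second current status model that satisfies (F.1) and (G.1) and has the same $F_0$ and $g_1$ on a small interval $U$ centered at $t$. Couple the samples so that they share the observations with inspection time in $U$.

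In both models the cumulative sum diagram converges uniformly to its convex population version, so the MLE is consistent in the interior of $U$. With probability tending to one it therefore jumps in each outer quarter of $U$. The convex minorant touches the diagram at these jumps, so between them the MLE equals the isotonic regression of the data in $U$. Hence the two MLEs coincide on the middle half of $U$. □

At interior points of the support, this contains Theorems 4.2 and 4.3 of Groeneboom, Jongbloed and Witte (2010), without their global conditions.

## 5. Discussion.

The inspection scheme enters the first order theory of the SMLE only through $I(h)$. The bias is the same in all the models, and undersmoothing preserves normality down to the order $h_n^*$. We have not optimized the powers of $\log n$ in Sections 2 and 3, since they do not appear in Theorem 4.1.

With more than one inspection our conditions are global, because the likelihood couples $\hat F_n(t)$ to distant values of $\hat F_n$. Groeneboom (1991) stated (4.2) under continuity conditions near $t$ alone, and we do not prove it in that generality. For several inspections we also do not treat inspection times that fail to cover the support of $F_0$. The maximum smoothed likelihood estimator in the nonseparated case is not considered here.

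## APPENDIX: TECHNICAL LEMMAS AND PROOFS

We work on the uniform scale with $n$ large. Constants in $\lesssim$ and $O(\cdot)$ are nonrandom and do not depend on $n$. Once an event has been shown to have probability tending to one, we argue on that event. Let $V=[t-\ell^3\beta,t+\ell^3\beta]$.

Let $\mathcal A$ be the class of sets $\{L\in J_1,R\in J_2,p\in J_3\}$, where the $J_i$ are intervals, possibly degenerate. For $A\in\mathcal A$ define the *band* $A_r=A\cap\{r<p\le2r\}$ and put $\nu_r=\mu(A_r)/r$. Sums over bands run over $r=r_0,2r_0,4r_0,\dots$.

**Lemma A.1.** *With probability tending to one the following hold for all $r>0$, both with $\Lambda=\ell$ for all $A\in\mathcal A$, and with $\Lambda=\lambda$ for all $A\in\mathcal A$ contained in $\{L,R\in V\}$:*

$$|(\mathbb P_n-P)A|\lesssim\sqrt{\Lambda P(A)/n}+\Lambda/n,\qquad\mathbb P_nA\lesssim P(A)+\Lambda/n,\tag{A.1}$$

$$|(\mathbb P_n-P)[1_{A_r}/p]|\lesssim\sqrt{\frac{\Lambda\nu_r}n}+\frac\Lambda{nr},\qquad\mathbb P_n[1_{A_r}/p^2]\lesssim\nu_r+\frac\Lambda{nr^2}.\tag{A.2}$$

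*If, on $A_r$, both $L$ and $R$ lie in one interval of length at most $5r$ on which $|e|\le\epsilon\le r/4$, then*

$$\mathbb P_n\Big[\frac{1_{A_r}}{\hat p}\Big]=\mathbb P_n\Big[\frac{1_{A_r}}p\Big]-\mu\Big[\frac{1_{A_r}\Delta e}p\Big]+O\Big(\frac{\epsilon^2\nu_r}r+\sqrt{\frac{\epsilon\Lambda\nu_r}{nr}}+\frac\Lambda{nr}\Big).\tag{A.3}$$

*If $|J|=s\le r/8$ and $\chi_J\Delta e\ge-4s$ on $A_r$, then, with $\nu=\mu[1_{A_r}|\chi_J|]/r$,*

$$\mathbb P_n[1_{A_r}\chi_J/\hat p]\le\mu[1_{A_r}\chi_J]+C\Big(s\nu+\sqrt{\frac{\Lambda\nu}n}+\frac\Lambda{nr}\Big).\tag{A.4}$$

*Proof.* Let $B_0$ be the whole space or $\{L,R\in V\}$, respectively, and let $N=2+nP(B_0)$. Then $\log N\lesssim\Lambda$. Split the range of each of $L,R,p$ into $O(N)$ intervals, each of which is a point or has mass at most $1/n$ under $P$ restricted to $B_0$. Every admissible $A$ lies between two members of a family of $O(N^6)$ sets, with probabilities differing by at most $6/n$. Bernstein's inequality and a union bound give (A.1).

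On a band, $p^{-j}$ is a mixture of indicators $1\{p\le z\}$ with total weight $O(r^{-j})$, for $j=1,2$. Since $P(A_r)\le2r^2\nu_r$, this gives (A.2).

For (A.3), note that $\hat p\ge p/2$, so $1/\hat p=1/p-\Delta e/p^2+O(\epsilon^2/p^3)$. The last term is handled by (A.2), and $P[1_{A_r}\Delta e/p^2]=\mu[1_{A_r}\Delta e/p]$. It remains to bound $(\mathbb P_n-P)[1_{A_r}\Delta e/p^2]$.

Cut the given interval into $O(r/\epsilon)$ pieces $J_j$ of length at most $\epsilon$. As $\hat F_n$ is monotone, $e$ has variation at most $4\epsilon$ on each piece. Thus $e1_{J_j}$ is a signed mixture of indicators of intervals, with total weight $O(\epsilon)$. By (A.1) and the Cauchy–Schwarz inequality,

$$\Big|(\mathbb P_n-P)\Big[\frac{1_{A_r}e(R)}{p^2}\Big]\Big|\lesssim\frac\epsilon{r^2}\sum_j\Big(\sqrt{\frac{\Lambda P(A_r,R\in J_j)}n}+\frac\Lambda n\Big)\lesssim\sqrt{\frac{\epsilon\Lambda\nu_r}{nr}}+\frac\Lambda{nr}.$$

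The same holds for $e(L)$, which proves (A.3).

Under the last hypothesis, $\hat p\ge p-4s$ if $R\in J$, and $\hat p\le p+4s$ if $L\in J$. Hence $\chi_J/\hat p\le\chi_J/p+8s|\chi_J|/p^2$, and (A.4) follows from (A.2). □

**Proof of Theorem 2.2.** Let $s=(\ell/n)^{1/3}$ and $m_0=C_0\ell s$, with $C_0$ large. The function $e$ is upper semicontinuous, so it attains its maximum $m$ at some $x_0$. Suppose $m>2m_0$. Note that $x_0\le1-m$.

Put $A=\{L>0,R<1\}$, $B=A\cap\{p\le8s\}$ and $Y=(\hat F_n(x_0)-s,\hat F_n(x_0))$. Since $\hat Q(y)\ge y-m$, we have $\hat Q(Y)\subset[x_0-s,x_0]$. By (2.4) and (A.1), some $\tau\in\hat Q(Y)$ satisfies $\Gamma_B(\tau)\lesssim s^2$. For $J=[\tau,\tau+s)$, (2.3) gives

$$\mathbb P_n[1_{B^c}\chi_J/\hat p]\ge-Cs^2.\tag{A.5}$$

On $J$ we have $e\ge m-2s$, so (A.4) applies to all bands of $A$ with $r\ge8s$, and $\nu\lesssim s$. There are $O(\ell)$ bands, and $\mu[1_B|\chi_J|]\lesssim s^2$. So the observations in $A$ contribute at most $\mu[1_A\chi_J]+C\ell s^2$ to the left-hand side of (A.5).

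For the other observations put $G_i=\int_Jg_i$ and $z=\tau+m_0<1$. On $J$ we have $\hat F_n\ge z$. By (A.1), their contribution is at most

$$\frac{(\tau+s)G_1+Cs^2}z-\frac{(1-\tau-s)G_2-Cs^2}{1-z}=G_1-G_2-\frac{(m_0-s)\{(1-z)G_1+zG_2\}-Cs^2}{z(1-z)}.$$

Condition (G.1) gives $(1-z)G_1+zG_2\gtrsim s$. Also $\mu[1_A\chi_J]+G_1-G_2=\mu[\chi_J]=0$. Therefore (A.5) implies $m_0s\lesssim\ell s^2$, which is false if $C_0$ is large.

The lower bound is the mirror image. Let $x_0$ maximize $-e(x-)$, take $Y=(\hat F_n(x_0-),\hat F_n(x_0-)+s)$ and $J=[\tau-s,\tau)$, and reverse the inequalities, including those in (A.4). □

From now on $\|e\|_\infty\le\alpha/4$. Let

$$q(x)=(x\vee\alpha)^{-1}+((1-x)\vee\alpha)^{-1},$$

so that $a\asymp q$ by (G.1). Using a smooth even cutoff in $u-v$, write $g=g^0+g^1$, where both parts are nonnegative and symmetric, $g^0$ is Lipschitz, and $g^1$ vanishes near the diagonal. Write $\kappa=\kappa^0+\kappa^1$ accordingly.

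**Lemma A.2.** *For bounded $\psi$, the equation $\mathcal L\phi=\psi$ has a unique bounded solution, and $\|\phi\|_\infty\lesssim\|\psi\|_\infty$. If $\psi$ has bounded variation and $\phi$ is extended by zero outside $(0,1)$, then*

$$\int_{[0,1]}q\,|d\phi|\lesssim\ell^2\|\psi\|_{\rm BV}.$$

*Proof.* With $b(u)=a(u)+\int\kappa(u,v)\,dv$, the equation reads

$$b(u)\phi(u)=\psi(u)+\int\kappa(u,v)\phi(v)\,dv.\tag{A.6}$$

After division by $b$, the right-hand side is a contraction in the supremum norm. Letting $|\phi(u)|$ approach its supremum gives $\|\phi\|_\infty\le\|\psi\|_\infty/\inf a$. Then (A.6) gives $b|\phi|\lesssim\ell\|\psi\|_\infty$.

Both $b$ and the integral in (A.6) are Lipschitz in $u$, so $\phi$ has bounded variation if $\psi$ has. By (G.2), $\int\kappa^1(\cdot,v)\phi(v)\,dv$ has Lipschitz constant $O(\|\phi\|_\infty)$. Moreover $|(\partial_u+\partial_v)\kappa^0|\lesssim(|u-v|\vee\alpha)^{-1}$. Integration by parts therefore yields, almost everywhere,

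$$\frac d{du}\int\kappa(u,v)\phi(v)\,dv=\int_{[0,1]}\kappa^0(u,v)\,d\phi(v)+O(\ell\|\phi\|_\infty).$$

The same formula for $1_{(0,1)}$ gives $|b'|\lesssim q^2+\ell$, and so $|b'\phi|\lesssim\ell q\|\psi\|_\infty$. Now differentiate (A.6) in the sense of measures and take total variations. Since $\int\kappa^0(u,v)\,du\le b(v)-a(v)$ and $\int q\lesssim\ell$,

$$\int_{(0,1)}b\,|d\phi|\le\int_{[0,1]}(b-a)\,|d\phi|+C\ell^2\|\psi\|_{\rm BV}.$$

The atoms of $b\,|d\phi|$ at $0$ and $1$ are $O(\ell\|\psi\|_\infty)$. Subtracting gives the claim. □

**Proof of Theorem 3.1.** For $0<x\le1$ let $A^x=\{L<x\le R\}$ and

$$\rho(x)=(\mathbb P_n-P)\Big[\frac{1_{A^x}}{p\vee\alpha}\Big]-\mu\Big[\frac{1_{A^x}\Delta e}{p\vee\alpha}\Big].$$

Put $\rho(0)=\rho(0+)$. For $\phi=\mathcal L^{-1}\psi$, Fubini's theorem gives $(\mathbb P_n-P)S_\phi-\int\psi e=\int_{[0,1]}\rho\,d\phi$. By Lemma A.2, (3.2) will follow from

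$$|\rho(x)|\lesssim\ell\alpha^2q(x).\tag{A.7}$$

We use Lemma A.1 with $\Lambda=\ell\le n\alpha^3$, and take $B=\{p\le\alpha\}$. The set $A'=\{L,R\in[x-3\alpha,x+3\alpha]\}$ satisfies

$$\mu(A')\lesssim\alpha^2q(x),\qquad P(A')+\mathbb P_n(A')\lesssim\alpha^3q(x).\tag{A.8}$$

For the bands of $A^x$ with $r\ge\alpha$ we have

$$\nu_r\lesssim r+1\{2r\ge x\wedge(1-x)\}\lesssim rq(x).$$

With $\epsilon=\alpha/4$, the error in (A.3) is thus $O(\alpha^2q(x))$ per band. Sum over the bands, use (A.8) for the intervals in $B$, and recall that $\mu(A^x)=1$. This gives

$$\rho(x)=-\Gamma_B(x)+O(\ell\alpha^2q(x)).$$

Apply (2.4) to an interval $Y$ of length $\alpha$ with endpoint $x$. By (A.8) we find a $\tau$ with $|\tau-x|\le2\alpha$ and $\Gamma_B(\tau)\lesssim\alpha^2q(x)$. Since $q(\tau)\asymp q(x)$, we get $|\rho(\tau)|\lesssim\ell\alpha^2q(x)$.

Let $J$ be the half-open interval between $x$ and $\tau$. Up to sign, $\rho(x)-\rho(\tau)$ is the expression defining $\rho$ with $\chi_J$ in place of $1_{A^x}$. By (A.8), the part coming from $B$ is $O(\alpha^2q(x))$. The bands of $\{R\in J\}$ and $\{L\in J\}$ with $r\ge\alpha$ have $\nu_r\lesssim\alpha q(x)$. By (A.2) and $|\Delta e|\le\alpha$, each contributes $O(\alpha^2q(x))$. This proves (A.7).

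For $\psi=1_J$ we have $|S_\phi|\lesssim1/\alpha$, and $PS_\phi^2\lesssim|J|$ by (3.1). Bernstein's inequality, a union bound and (3.2) give (3.3) for intervals with endpoints in $n^{-1}\mathbb Z$. Rounding the endpoints changes $\int_Je$ by $O(1/n)$. □

We turn to the behavior near $t$. Let $I(u,h)$ denote $I(h)$ with $u$ in place of $t$, and let $\bar g=\sup_{V\times V}g$. By the decomposition $g=g^0+g^1$ and (2.2), for small $h$ and $u$ near $t$,

$$|I(u,h)-I(h)|\lesssim|u-t|\log(1/h),\qquad1\lesssim I\lesssim\ell,\qquad\bar g\lesssim I/\ell.\tag{A.9}$$

In particular $\eta\gtrsim n^{-2/3}$. For $J\subset V$ and $0\le r<r'\le\beta$,

$$\mu[1\{r<p\le r'\}\chi_J]=\int_J\int_r^{r'}\{g(u-z,u)-g(u,u+z)\}\,dz\,du=O(|J|\beta^2).\tag{A.10}$$

Since $\mu[\chi_J]=0$, the same bound holds for $\mu[1\{p>\beta\}\chi_J]$.

Let $\xi^*(J)$ be the supremum of $|\xi(J')|$ over intervals $J'\subset J$, and put

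$$\Xi(x)=\sup_{0\le d\le\lambda^2}\big\{\eta^{-1}\xi^*([x-d\delta,x+d\delta])-d^2/4\big\}.$$

Define $W_n(v)=\eta^{-1}\xi([t,t+\delta v))$ for $v\ge0$, and $W_n(v)=-\eta^{-1}\xi([t+\delta v,t))$ for $v<0$.

**Lemma A.3.** *With probability tending to one, $\xi^*(J)\lesssim\lambda\eta\langle J\rangle$ for all $J\subset V$ with $|J|\le2H$. Furthermore, $\mathrm E\,\Xi(x)\lesssim1$ for $|x-t|\le H$, and $W_n\rightsquigarrow W$ uniformly on compact sets.*

*Proof.* Fix $J\subset V$ with $|J|\le3H$. The functions $1\{p>\beta\}\chi_{J'}/p$, $J'\subset J$, form a VC class. Its envelope is bounded by $1/\beta$ and has second moment $\int_JI(u,\beta)\,du\sim I|J|$. Theorem 2.14.1 in van der Vaart and Wellner (1996) gives $\mathrm E\,\xi^*(J)\lesssim\sqrt{I|J|/n}\le\eta\langle J\rangle$.

By Talagrand's (1996) inequality, the supremum $T$ of $|\mathbb P_n-P|$ over a class bounded by $b$, with second moments at most $\sigma^2$, exceeds $C(\mathrm ET+\sigma\sqrt{z/n}+bz/n)$ with probability at most $\exp(-z)$. As $1/(n\beta)\le\eta$,

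$$\Pr\{\xi^*(J)>C\eta\langle J\rangle(1+z)\}\le\exp(-z).$$

A union bound over the $\ell^{O(1)}$ intervals with endpoints in a grid of mesh $\delta$ gives the first claim. Summing the resulting bounds for the expected positive parts over integer $d$ gives the second.

No interval with $p>\beta$ has both endpoints in $J$. So by (A.9) and (A.10), the covariances of $W_n$ converge to those of $W$. Its summands are $O(\delta/\beta)=o(1)$. The central limit theorem for VC classes changing with $n$ [van der Vaart and Wellner (1996), Theorem 2.11.22] gives the last claim. □

**Proof of Theorem 3.2.** All intervals $J$ below have length at most $2H$. Write $V_j=[t-j\beta,t+j\beta]$.

*Step 1: long intervals.* We show that, for $J\subset V$,

$$\mathbb P_n[1\{p>\beta\}\chi_J/\hat p]=\xi(J)-I\int_Je+O(\eta/\ell).\tag{A.11}$$

Apply (A.3), with $\Lambda=\ell$ and $\epsilon=\alpha/4$, to the bands of $\{R\in J\}$ and $\{L\in J\}$ with $r\ge\beta$. Here $\nu_r\lesssim H$, so the errors add up to

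$$O\big(\alpha^2H/\beta+\sqrt{\alpha\ell H/(n\beta)}+\ell/(n\beta)\big)=O(\eta/\ell).$$

By (A.10), $\mathbb P_n[1\{p>\beta\}\chi_J/p]=\xi(J)+O(H\beta^2)$. The remaining term is

$$\mu\Big[\frac{1\{p>\beta\}\chi_J\Delta e}p\Big]=\int_JI(u,\beta)e(u)\,du-\int_J\int_{|v-u|>\beta}\frac{g(u,v)}{|u-v|}e(v)\,dv\,du.$$

By (A.9), replacing $I(u,\beta)$ by $I$ costs $n^{-1}\ell^{O(1)}$. On $r<|v-u|\le2r$, the function $g(u,v)/|u-v|$ has supremum and variation $O(1/r)$ in $v$. By (3.3), this range contributes $O(\sqrt{\ell/(nr)})$ to the inner integral. The double integral is therefore $O(H\sqrt{\ell/(n\beta)})=O(\eta/\ell)$, and (A.11) follows.

In the remaining steps we use Lemma A.1 with $\Lambda=\lambda$. There are only $O(\lambda)$ bands between $\delta$ and $\beta$.

*Step 2: a local maximum principle.* With $s=\lambda\delta$, we show that

$$|e(x)|\lesssim s(1+|x-t|/\beta)\qquad\text{for all }x.\tag{A.12}$$

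Let $x_0$ maximize $e(x)-s|x-t|/\beta$, and put $m=e(x_0)$. Then $|x_0-t|\le\alpha\beta/s=o(\ell^3\beta)$, and $e\le m+2s$ within distance $2\beta$ of $x_0$. For $Y=(\hat F_n(x_0)-s,\hat F_n(x_0))$, the set $\hat Q(Y)$ lies within $\alpha$ of $x_0$, and hence in $[x_0-3s,x_0]$.

Take $B=\{p\le8s\}$. By (2.4) and (A.1), some $\tau\in\hat Q(Y)$ satisfies $\Gamma_B(\tau)\lesssim\bar gs^2+\lambda/(ns)\lesssim\eta$. On $J=[\tau,\tau+s)$ we have $e\ge m-2s$. So (A.4) applies to the bands of $\{L,R\in V,\ p\le\beta\}$ with $r\ge8s$, and $\nu\lesssim\bar gs$. Its error term is

$$O\big(\eta\{\lambda^2/\ell+\lambda/\sqrt\ell+s/r\}\big),$$

and these errors sum to $O(\eta)$. Together with (2.3), (A.10) and (A.11), this gives

$$-C\eta\le\Gamma_B(\tau+s)-\Gamma_B(\tau)\le\xi(J)-Is(m-2s)+C\eta.$$

By Lemma A.3, $|\xi(J)|\lesssim\lambda^{3/2}\eta$. Since $Is^2=\lambda^2\eta$, we conclude that $m\le Cs$. This is the upper bound in (A.12). The lower bound is its mirror image, as in the proof of Theorem 2.2.

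*Step 3: intermediate intervals.* Let $J=[x,x')\subset V_{13}$, and let $A^*=\{\gamma<p\le\beta\}$. Note that $\chi_J=1_{A^x}-1_{A^{x'}}$. By (A.12), we may apply (A.3) with $\epsilon=Cs$ to the bands of $A^x\cap A^*$ and $A^{x'}\cap A^*$. These have $\nu_r\lesssim\bar gr$. The errors are again $O(\eta\{\lambda^2/\ell+\lambda/\sqrt\ell+s/r\})$, and since now $r\ge\gamma=\lambda s$, they sum to $O(\eta/\lambda)$.

The bands of $\{R\in J\}\cap A^*$ and $\{L\in J\}\cap A^*$ have $\nu_r\lesssim\bar g|J|$. So (A.2) and (A.10) give

$$|\mathbb P_n[1_{A^*}\chi_J/p]|\lesssim\eta\{\lambda^{3/2}\ell^{-1/2}\langle J\rangle+1/\lambda\}.$$

Finally,

$$\mu[1_{A^*}\chi_J\Delta e/p]=\int_{\gamma<|z|\le\beta}\frac1{|z|}\int_Jg(u,u+z)\{e(u)-e(u+z)\}\,du\,dz.$$

Replacing $g$ here by $g(t,t)\lesssim I/\ell$ costs $n^{-1}\ell^{O(1)}$. Combining these bounds with (2.3) and (A.11), we obtain

$$\Big|I\int_Je-\xi(J)+\Gamma(x')-\Gamma(x)\Big|\lesssim\frac{\eta\langle J\rangle}\lambda+\frac\lambda\ell\,I\sup_{|z|\le\beta}\Big|\int_{J+z}e\Big|.\tag{A.13}$$

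*Step 4: the size of $\Gamma$.* Let $x\in V_{12}$, and let $N(x)$ be the number of observations with $L,R\in[x-2\gamma,x+2\gamma]$. Then

$$\mathrm EN(x)\lesssim n\bar g\gamma^3\lesssim\lambda^6/\ell,\tag{A.14}$$

and $N(x)\lesssim\lambda$ uniformly in $x$, by (A.1). For $Y=(x,x+\delta)$, (A.12) shows that $\hat Q(Y)$ lies within $O(\lambda\delta)$ of $x$. By (2.4), some $\tau\in\hat Q(Y)$ satisfies $\Gamma(\tau)\le\eta N(x)$. Put $d=|\tau-x|/\delta\lesssim\lambda$.

If $\tau\le x$, then $\hat F_n\ge x$ on $[\tau,x)$, so $I\int_\tau^xe\ge\eta d^2/2$. If $\tau>x$, then $\hat F_n\le x+\delta$ on $[x,\tau)$, so $I\int_x^\tau e\le\eta(d-d^2/2)$. For the interval between $x$ and $\tau$, the right-hand side of (A.13) is $O(\eta)$ by (A.12). In both cases, therefore,

$$\Gamma(x)\le\eta\{N(x)+\Xi(x)+C\}.$$

Let $\Omega_n$ be the intersection of the events used so far. Lemma A.3 and (A.14) give $\mathrm E\,\Gamma(x)1_{\Omega_n}\lesssim\eta$ for $|x-t|\le H$. The uniform bounds for $N$ and $\xi^*$ give $\Gamma\lesssim\lambda^2\eta$ throughout $V_{12}$.

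*Step 5: the last term in (A.13).* Let

$$\Theta_j=\sup_{J\subset V_j}\frac{I\,|\int_Je|}{\eta\langle J\rangle}.$$

By (A.13), Step 4 and Lemma A.3, $\Theta_j\lesssim\lambda^2+(\lambda/\ell)\Theta_{j+1}$ for $j\le11$. By (A.12), $\Theta_{12}\lesssim\lambda\sqrt{H/\delta}\lesssim\ell^9$. Ten iterations give $\Theta_2\lesssim\lambda^2$. For $J\subset V_1$, the last term in (A.13) is then $O(\lambda^3\eta\langle J\rangle/\ell)$, which proves (3.4). □

**Lemma A.4.** *Let $h\to0$ and $h/\delta\to\infty$. Let $\psi=\psi_n$ vanish outside $[t-h,t+h)$, with $\|\psi\|_{\rm BV}\lesssim1$ and $\|\psi\|_2^2\asymp h$. Then*

$$\frac{\sqrt{nI(h)}}{\|\psi\|_2}\int\psi e\rightsquigarrow\mathcal N(0,1).$$

*Proof.* By passing to subsequences, it suffices to treat two cases.

*The case $h\le H$.* Here $I(h)\sim I$. Integrate (3.4) using the representation $\psi=-\int1_{[t-h,x)}\,d\psi(x)$. With the bound on the expectation of $\Gamma$, this gives

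$$I\int\psi e=(\mathbb P_n-P)[1\{p>\beta\}\Delta\psi/p]+O_p(\eta)+o_p(\eta\sqrt{h/\delta}).$$

By (A.9) and (A.10), the first term has variance asymptotic to $I\|\psi\|_2^2/n\asymp\eta^2h/\delta$. Its summands are $O(1/(n\beta))=o(\eta)$, so the Lindeberg–Feller theorem applies.

*The case $h>H$.* The bound in (3.2) is now $o(\sqrt{h/(nI(h))})$. Write

$$\mathcal L\psi(u)=I(u,h)\psi(u)-\int_{|v-u|>h}\kappa(u,v)\psi(v)\,dv+\int_{|v-u|\le h}\kappa(u,v)\{\psi(u)-\psi(v)\}\,dv.$$

The second term is $O\big(h+hg(t,t)/(h+|u-t|)\big)$. In the third, use Minkowski's inequality and $\|\psi-\psi(\cdot+z)\|_2\lesssim|z|^{1/2}$. With (A.9) we get

$$\|\mathcal L\psi-I(h)\psi\|_2\lesssim g(t,t)\sqrt h+h=o\big(\sqrt{hI(h)}\big).\tag{A.15}$$

By (3.1), we may therefore replace $\mathcal L^{-1}\psi$ by $\psi/I(h)$ in (3.2), at a cost $o_p(\sqrt{h/(nI(h))})$.

Since $\mu[\Delta\psi]=0$ and $\|\psi-\psi(\cdot+z)\|_1\lesssim|z|$, we have $PS_\psi=O(\alpha^2)$ and $PS_\psi^2=\int\psi\mathcal L\psi+O(\alpha)$. By (A.15), the variance of $S_\psi$ is asymptotic to $I(h)\|\psi\|_2^2$. Finally $|S_\psi|\lesssim1/\alpha=o(\sqrt{nh})$, so the Lindeberg–Feller theorem applies again. □

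**Proof of Theorem 4.1.** (i) The substitution $y=F_0(x)$ gives $hU_n(w,h)=\int\psi e$, where

$$\psi(y)=\frac{w\big((t-F_0^{-1}(y))/h\big)}{f_0(F_0^{-1}(y))}.$$

This function is supported within $O(h)$ of $F_0(t)$, and satisfies $\|\psi\|_{\rm BV}\lesssim1$ and $\|\psi\|_2^2\sim h\int w^2/f_0(t)$. The change of scale divides $I(h)$ by $f_0(t)$ asymptotically, so $\delta\sim f_0(t)h_n^*$. Now apply Lemma A.4 with a constant multiple of $h$.

(ii) On the uniform scale define

$$\mathbb S_n(v)=\frac{\hat F_n(t+\delta v)-t}\delta,\qquad\tau_n(y)=\frac{\hat Q(t+\delta y)-t}\delta.$$

By (3.4), uniformly for $|v|\le\lambda^2$,

$$\Psi_n(v):=\int_0^v\mathbb S_n+\frac{\Gamma(t+\delta v)-\Gamma(t)}\eta=W_n(v)+\frac{v^2}2+O\Big(\frac{\sqrt{1+|v|}}\lambda\Big).$$

Fix $y$. By Theorem 3.2, $|\tau_n(y)|\lesssim\lambda$. By (A.14), $N(t)=0$ with probability tending to one, and then $\Gamma=\Gamma_\emptyset$ on $[t-\gamma,t+\gamma]$. By Lemma 2.1, $\tau_n(y)$ thus minimizes $\Gamma(t+\delta v)$. It also minimizes the convex function $\int_0^v\mathbb S_n-yv$. Hence it minimizes $\Psi_n(v)-yv$ over $|v|\le\lambda^2$.

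This minimum is at most $\Psi_n(0)=0$, while $|W_n(v)|\le\Xi(t)+v^2/4$. So $\tau_n(y)=O_p(1)$. By Lemma A.3 and the argmax continuous mapping theorem [van der Vaart and Wellner (1996), Theorem 3.2.2],

$$\tau_n(y)\rightsquigarrow\operatorname{argmin}_v\{W(v)+v^2/2-yv\},$$

jointly for finitely many $y$. The limit is almost surely unique and has a continuous distribution. We now use the switch relation, as in Groeneboom and Jongbloed (2014): $\mathbb S_n(v)\ge y$ if and only if $\tau_n(y)\le v$. It shows that the finite-dimensional distributions of $\mathbb S_n$ converge to those of $\mathbb S$.

By Skorokhod's representation we may assume almost sure convergence at all rationals. Monotonicity then gives local boundedness, and $\mathbb S_n(v_n)\to\mathbb S(v)$ whenever $v_n\to v$ and $\mathbb S$ is continuous at $v$. This covers all but countably many $v$. It almost surely covers $v=0$, because $\mathrm E\,\mathbb S(v)=v$ is continuous. In terms of the original scale,

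$$\frac{U_n(w,h)}\delta=\int w(v)\{\mathbb S_n(x_n(v))-x_n(v)\}\,dv,\qquad x_n(v)=\frac{F_0(t-hv)-F_0(t)}\delta\to-cv.$$

Dominated convergence proves (ii).

(iii) Suppose $h/h_n^*\to c<\infty$ along a subsequence. By (2.2), $\sqrt{nhI(h)}\,f_0(t)h_n^*\to\sqrt c$. So the left-hand side of (4.1) converges to $\sqrt c$ times the limit in (ii). The latter is bounded in absolute value by $\|w\|_1(|\mathbb S(-c)|+|\mathbb S(c)|+c)$. Since $\log\Pr(|Z|>z)\sim-2z^3/3$ [Groeneboom (1989)], its tails are lighter than those of any nondegenerate normal law. □

## REFERENCES

Birgé, L. (1999). Interval censoring: A nonasymptotic point of view. *Math. Methods Statist.* **8** 285–298.

Durot, C. and Lopuhaä, H. P. (2014). A Kiefer–Wolfowitz type of result in a general setting, with an application to smooth monotone estimation. *Electron. J. Stat.* **8** 2479–2513.

Geskus, R. B. and Groeneboom, P. (1996, 1997). Asymptotically optimal estimation of smooth functionals for interval censoring, parts 1 and 2. *Statist. Neerlandica* **50** 69–88 and **51** 201–219.

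Geskus, R. B. and Groeneboom, P. (1999). Asymptotically optimal estimation of smooth functionals for interval censoring, case 2. *Ann. Statist.* **27** 627–674.

Groeneboom, P. (1989). Brownian motion with a parabolic drift and Airy functions. *Probab. Theory Related Fields* **81** 79–109.

Groeneboom, P. (1991). Nonparametric maximum likelihood estimators for interval censoring and deconvolution. Technical report, Stanford Univ.

Groeneboom, P. (1996). Lectures on inverse problems. In *Lecture Notes in Math.* **1648** 67–164. Springer, Berlin.

Groeneboom, P. (2014). Maximum smoothed likelihood estimators for the interval censoring model. *Ann. Statist.* **42** 2092–2137.

Groeneboom, P. (2025). Nonparametric least squares estimators for interval censoring. arXiv:2511.01103.

Groeneboom, P. and Hendrickx, K. (2017). The nonparametric bootstrap for the current status model. *Electron. J. Stat.* **11** 3446–3484.

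Groeneboom, P. and Jongbloed, G. (2014). *Nonparametric Estimation under Shape Constraints*. Cambridge Univ. Press, Cambridge.

Groeneboom, P., Jongbloed, G. and Witte, B. I. (2010). Maximum smoothed likelihood estimation and smoothed maximum likelihood estimation in the current status model. *Ann. Statist.* **38** 352–387.

Groeneboom, P. and Ketelaars, T. (2011). Estimators for the interval censoring problem. *Electron. J. Stat.* **5** 1797–1845.

Groeneboom, P. and Wellner, J. A. (1992). *Information Bounds and Nonparametric Maximum Likelihood Estimation*. Birkhäuser, Basel.

Schick, A. and Yu, Q. (2000). Consistency of the GMLE with mixed case interval-censored data. *Scand. J. Statist.* **27** 45–55.

Talagrand, M. (1996). New concentration inequalities in product spaces. *Invent. Math.* **126** 505–563.

van der Vaart, A. W. and van der Laan, M. J. (2003). Smooth estimation of a monotone density. *Statistics* **37** 189–203.

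van der Vaart, A. W. and Wellner, J. A. (1996). *Weak Convergence and Empirical Processes*. Springer, New York.
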